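\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notations}[thm]{Notations}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\sC}{{\mathcal C}} \newcommand{\sE}{{\mathcal E}}
\newcommand{\sI}{{\mathcal I}} \newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}} \newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sS}{{\mathcal S}} \newcommand{\sT}{{\mathcal T}}
\newcommand{\PP}{{\mathbb P}} \newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}} \newcommand{\bV}{{\bf V}}
\newcommand{\ord}{\operatorname{ord}} \newcommand{\rank}{\operatorname{rank}}
\newcommand{\Spec}{\operatorname{Spec}} \newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}} \newcommand{\shom}{{\mathcal H}om}

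\begin{document}
\title[Restriction theorems for strong semistability]
{Restriction theorems for strong semistability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Mehta-Ramanathan restriction theorem fails for strong
semistability. In every characteristic $p>0$ and every degree $d\geq 5$, the
plane curves on which $\Omega_{\PP^2}$ is not strongly semistable are Zariski
dense.

We also prove that the theorem holds on every nonsingular projective variety
once ``general'' is replaced by ``very general''. The bound on the degree of
the hypersurface depends only on the rank of the sheaf and on the dimension
and degree of the variety.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a nonsingular projective variety of dimension $n\geq 2$ over an
algebraically closed field $k$, with a very ample divisor $H$. By a theorem of
Mehta and Ramanathan [MR], a slope semistable sheaf on $X$ stays semistable on
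a general hypersurface of suitable large degree. In characteristic $0$,
Flenner [Fl] bounded this degree in terms of $n$, $H^n$ and the rank.

In characteristic $p>0$, semistability is preserved neither by tensor products
nor by the Frobenius map $F$. The notion with good formal properties is
{\em strong semistability}, which asks that $F^{e*}E$ be semistable for every
$e\geq 0$. On curves, this is also the notion which governs Hilbert-Kunz
multiplicities and $F$-thresholds ([T1], [TrW]). Our subject is the following
problem (see [B] and [L2]).

\vspace{5pt}
{\bf Question}.\quad Let $E$ be strongly semistable on $X$ and let $d\gg 0$.
Is $E|_D$ strongly semistable for a general $D\in |dH|$? Is this true at least
for a very general $D$?
\vspace{5pt}

Langer [L1] proved an effective restriction theorem in characteristic $p$. His
bound grows with the discriminant, and $F^*$ multiplies the discriminant by
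$p^2$. So it handles all the $F^{e*}E$ at once only when the discriminant
vanishes. Maruyama's theorem [Ma2] handles them all when $\rank E<n$. In [L2]
the second part of the question is answered affirmatively under a sign
condition on the slopes of $\Omega_X$, which holds for instance for most Fano
and Calabi-Yau varieties.

In the other direction, Brenner [B] found nonsingular plane curves of
arbitrarily large degree on which $\Omega_{\PP^2}$ is not strongly semistable.
This excludes a theorem for {\em all} nonsingular curves, but not one for
general curves. Monsky's pencil of quartics in characteristic $2$ ([Mo1])
shows that strong semistability is not an open condition. To our knowledge
both parts of the question have remained open.

Our first result is motivated by Trivedi's proof [T2] that $F$-thresholds can accumulate.
It uses the bundles of Gieseker [G], which are the successive Frobenius roots
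of an unstable bundle on a curve with totally degenerate reduction. Trivedi
turns them into a bounded family of syzygy bundles of three linear forms, in
which the first unstable Frobenius pull back occurs arbitrarily late. There the
curve is fixed and the linear forms vary. Here we fix the linear forms $x,y,z$,
whose syzygy bundle $\Omega_{\PP^2}(1)$ is strongly semistable, and we produce
the same late instability by varying the curve near a totally degenerate one.

\begin{thm}\label{t1}
Let $k$ be an algebraically closed field of characteristic $p>0$, let
$d\geq 5$ and let $V=\Omega_{\PP^2}(1)$. Let $\epsilon\in\{1,2\}$ be congruent
to $dp$ modulo $2$. Let $U\subseteq |\sO_{\PP^2}(d)|$ be a nonempty open set.
Then, for every $e\gg 0$, there is a nonsingular curve $C\in U$ such that
$F^{(e-1)*}V|_C$ is semistable and $F^{e*}V|_C$ is an extension of line bundles
$$0\longrightarrow L\longrightarrow F^{e*}V|_C\longrightarrow L'
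\longrightarrow 0,\quad\mbox{where}\quad \deg L-\deg L'=\epsilon.$$
\end{thm}

So the first part of the question has a negative answer. For the numerical
invariants of plane curves this means the following.

\begin{cor}\label{c1}
With $d$, $\epsilon$ and $U$ as above, for every $e\gg0$ there is a nonsingular
curve in $U$ whose homogeneous coordinate ring $(R,{\bf m})$ has $F$-threshold
and Hilbert-Kunz multiplicity
$$c^{\bf m}({\bf m})=\frac32+\frac{\epsilon}{2dp^e},\qquad
e_{HK}(R)=\frac{3d}{4}+\frac{\epsilon^2}{4dp^{2e}}.$$
In particular both invariants take infinitely many values on every nonempty
open set of plane curves of degree $d$.
\end{cor}

To prove Theorem~\ref{t1} we degenerate $C$ to a union of $d$ lines. We then
change the model of $\PP(F^{e*}V)$ so that a section of negative
self-intersection appears on the closed fiber. The model depends on integers
attached to the nodes, and these integers dictate the speeds at which the nodes
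are smoothed. For large $e$ there are enough choices to escape any given
hypersurface of $|\sO(d)|$. The integers at the nodes are modelled on
admissible covers [HM], and smoothing by a dimension count is borrowed from the
theory of limit linear series [EH].

\vspace{5pt}

The second part of the question has a positive answer, with a bound of
Flenner's type.

\begin{thm}\label{t2}
Given integers $n\geq 2$ and $r,\delta\geq 1$, there is an integer
$d_0=d_0(n,r,\delta)$ with the following property. Let $X$ be a nonsingular
projective variety of dimension $n$ over an algebraically closed field $k$ of
characteristic $p>0$, and let $H$ be very ample with $H^n=\delta$. Let $E$ be a
strongly semistable torsion free sheaf of rank at most $r$ on $X$. Then, for
every $d\geq d_0$, the restriction of $E$ to the geometric generic member of
$|dH|$ is strongly semistable.

In particular, if $k$ is uncountable, then $E|_D$ is strongly semistable for a
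very general $D\in|dH|$.
\end{thm}

There is no hypothesis on $\Omega_X$, and $d_0$ is independent of $p$ and of
the Chern classes of $E$. Applying the theorem to graded pieces, we see that
strong Harder-Narasimhan filtrations restrict to strong Harder-Narasimhan
filtrations on the generic hypersurface.

The proof, like those of [G] and [T2], involves Frobenius roots. We degenerate a
counterexample to a torus equivariant sheaf on $\PP^n$. Like Gieseker's bundle,
such a sheaf has Frobenius roots of all orders, provided one allows fractional
weights. We show that the instability descends to a root of high order, and
that this root is too close to the trivial bundle to carry it.

Section~2 collects standard facts. Theorem~\ref{t1} is proved in Section~3 and
Theorem~\ref{t2} in Section~4.

\section{Preliminaries}

\noindent{\bf Definition/Notations}.\quad From now on $k$ is algebraically
closed of characteristic $p>0$, and $F$ is the absolute Frobenius map. A
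torsion free sheaf $E$ on a nonsingular polarized projective variety has slope
$\mu(E)=\deg E/\rank E$. It is {\em semistable} if no subsheaf has larger
slope. The first and last slopes of its HN (Harder-Narasimhan) filtration are
denoted by $\mu_{max}(E)$ and $\mu_{min}(E)$. The HN filtration is {\em strong}
if its graded pieces are strongly semistable.

\begin{rmk}\label{r1} We use the following known results.
\begin{enumerate}
\item The HN filtration commutes with extension of the ground field, and
semistability is preserved by finite separable pull back (see [HL], Sections
1.3, 1.6 and the proof of Lemma~3.2.2). Semistability is open in flat families
([Ma1]).
\item For $e\gg0$ the HN filtration of $F^{e*}E$ is strong (Theorem~2.7 of
[L1]).
\item Modulo torsion, tensor products of strongly semistable sheaves are
strongly semistable ([RR]; see also Theorem~6.1 of [L1]). Hence so are exterior
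powers.
\item Let $C$ be a nonsingular plane curve of degree $d$ with homogeneous
coordinate ring $(R,{\bf m})$. If $F^{e*}(\Omega_{\PP^2}(1)|_C)$ has two HN
slopes, with difference $l>0$, then by [TrW] and [T1] respectively,
$$c^{\bf m}({\bf m})=\frac32+\frac{l}{2dp^e},\qquad
e_{HK}(R)=\frac{3d}4+\frac{l^2}{4dp^{2e}}.$$
Thus Corollary~\ref{c1} follows from Theorem~\ref{t1}.
\item Let $B$ be a complete Noetherian local ring with residue field $k$. Let
$\sC\to\Spec B$ be a flat projective family of curves and let $Y\to\sC$ be
smooth and projective. The sections of $Y$ over the fibers of $\sC$ form an
open subscheme $\Sigma$ of the Hilbert scheme of $Y/B$. If $s$ is a section
over the closed fiber and $N=s^*T_{Y/\sC}$, then
$$\dim\sO_{\Sigma,s}\geq \dim B+\chi(N).$$
Indeed, deformations of $s$ have tangent space $H^0(N)$ and obstructions in
$H^1(N)$. So $\widehat\sO_{\Sigma,s}$ is a quotient of a power series ring over
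$B$ in $h^0(N)$ variables by $h^1(N)$ equations (see Section~I.2 of [Ko]).
\end{enumerate}
\end{rmk}

The argument for the next lemma goes back to [PR]. We include it to make clear
that it works in every characteristic.

\begin{lemma}\label{kernel}
Let $M=\ker\big(H^0(\PP^n,\sO(d))\otimes\sO\to\sO(d)\big)$, and let
$C\subset\PP^n$ be a nonsingular plane curve of degree $d$. Then
$\mu_{min}(M|_C)\geq -2$.
\end{lemma}
\begin{proof}
The bundle $M|_C$ is the direct sum of a trivial bundle and
$M_C=\ker(H^0(\sO_C(d))\otimes\sO_C\to\sO_C(d))$. If $g$ is the genus of $C$,
then $M_C^\vee$ has rank $N=d^2-g\geq g$ and degree $N+g$. We must show that a
subbundle $W\subseteq M_C^\vee$ of rank $a$ has degree at most $2a$. This is
clear if $a=N$.

Otherwise $G=M_C^\vee/W$ is globally generated, and $H^0(G^\vee)=0$. As $C$ is
a curve, $N-a+1$ sections generate $G$. Dualizing, we get an exact sequence
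$$0\longrightarrow G^\vee\longrightarrow \sO_C^{N-a+1}\longrightarrow\det G
\longrightarrow0,$$
so $h^0(\det G)\geq N-a+1$. If $\det G$ is special then $\deg G\geq 2(N-a)$ by
Clifford's theorem. If not, then $\deg G\geq N-a+g$ by Riemann-Roch. In both
cases $\deg W=N+g-\deg G\leq 2a$.
\end{proof}

\section{Failure of restriction to general curves}

For $q=p^e$, the bundle $F^{e*}V$ is the kernel of
$(x^q,y^q,z^q):\sO^3\to\sO(q)$. It has slope $-q/2$, and $(F^{e*}V)(a)$ has no
nonzero section for $a<q$. So $V$ is strongly semistable on $\PP^2$.

\begin{notations}\label{n1}
Fix $d\geq5$. Indices $i,j,l$ run over $0,\ldots,d-1$. Put
$$\ell_0=x,\qquad \ell_j=y-m_jx-b_jz\quad(j\geq1).$$
Let $A$ be the localization of $k[m_j,b_j]$ which expresses that the $m_j$ are
distinct and that no three of these lines meet. Thus the $b_j$ are distinct,
and all the nodes $\ell_i=\ell_j=0$ lie in the chart $z=1$. We take a variable
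$t_{ij}$ for each unordered pair $i\neq j$, and consider the family of curves
$$f=\prod_l\ell_l-\sum_{i<j}t_{ij}\,z^2\,\Pi_{ij},\quad\mbox{where}\quad
\Pi_{ij}=\prod_{l\neq i,j}\ell_l.$$
In the chart $z=1$ let $A_{ij}=A[x,y,\Pi_{ij}^{-1}]$. The ideal generated by
all the $t_{ij}$ is denoted by $(t)$.
\end{notations}

\begin{lemma}\label{l1}
\begin{enumerate}
\item The ${\rm PGL}_3$-translates of the members of this family are dense in
$|\sO(d)|$.
\item For each pair $i<j$ there is $T_{ij}\in A[[t]]$, congruent to $t_{ij}$
modulo $(t)^2$, with the following property. For every $N$ there are
$X_i,X_j\in A_{ij}[t]$, congruent to $\ell_i,\ell_j$ modulo $(t)$, such that
$$f/\Pi_{ij}\equiv X_iX_j-T_{ij}\pmod{(t)^N}.$$
In particular $A[[t]]=A[[T]]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) At a point with $t=0$, varying $m,b,t$ and the coordinates gives, modulo
$f$, all the tangent vectors
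$$\sum_i\lambda_i\prod_{l\neq i}\ell_l+\sum_{i<j}c_{ij}z^2\Pi_{ij},$$
where $c_{ij}\in k$ and $\lambda_i$ is a linear form modulo $\ell_i$. Suppose
such a form is a multiple of $f$. Evaluating at the nodes gives $c_{ij}=0$, and
restricting to the lines gives $\lambda_i\in k\ell_i$. So these vectors span a
space of dimension $2d+\binom d2=\dim|\sO(d)|$.

(2) For $N=1$ take $X_i=\ell_i$, $X_j=\ell_j$ and $T_{ij}=0$. Suppose the
congruence holds modulo $(t)^N$. Since $A_{ij}=A\oplus(\ell_i,\ell_j)$, the part
of degree $N$ in $t$ of $f/\Pi_{ij}-X_iX_j+T_{ij}$ can be written as
$\ell_ig+\ell_jg'-c$. Here $c\in A[t]$, and $g,g',c$ are homogeneous of degree
$N$ in $t$. Adding $g'$ to $X_i$, $g$ to $X_j$ and $c$ to $T_{ij}$ gives the
congruence modulo $(t)^{N+1}$. At the first step $c=t_{ij}$.
\end{proof}

The next lemma provides the integers attached to the nodes. The node $ij$ will
be smoothed to order $a_{ij}$.

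\begin{lemma}\label{l2}
Fix an integer $\kappa\geq 1$. For every sufficiently large power $q$ of $p$
there are positive integers $w_{ij}$, $a_{ij}$ (indexed by unordered pairs) and
$\sigma_1,\ldots,\sigma_{d-1}$ such that, with $\sigma_0=0$,
\begin{enumerate}
\item $\sum_{j\neq 0}w_{0j}=q+\epsilon$, and $\sum_{j\neq i}w_{ij}=q$ for
$i\geq1$;
\item $w_{01}=w_{02}=1$ and $p\nmid w_{03}$;
\item $a_{ij}w_{ij}=\sigma_i+\sigma_j$, and $q\min a_{ij}>\max\sigma_j$;
\item $\sum_{i<j} c_{ij}a_{ij}\neq0$ for every nonzero integer vector $(c_{ij})$
with all $|c_{ij}|\leq\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G$ be the complete graph on $0,\ldots,d-1$ with the edges $01$ and $02$
removed. For a small $\beta>0$ and distinct $j,l\geq3$, put
$$\alpha_{0j}=\frac1{d-3},\qquad \alpha_{1j}=\alpha_{2j}=\beta,\qquad
\alpha_{12}=1-(d-3)\beta,\qquad
\alpha_{jl}=\frac1{d-3}-\frac{2\beta}{d-4}.$$
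These are positive numbers on the edges of $G$, with sum $1$ at each vertex.

The graph $G$ is connected and contains a triangle. So every vector in $\Z^d$
with even total is the vector of vertex sums of some integer weighting of its
edges. Since $dq+\epsilon$ is even, we can round $q\alpha$ and correct it by a
bounded amount to get an integer solution $w^0$ of (1), with
$w^0_{01}=w^0_{02}=1$ and $w^0=q\alpha+O(1)$ on $G$.

Each $4$-cycle of $G$, with alternating signs on its edges, gives a weighting
$\gamma_h$ whose vertex sums vanish. Using the cycle $(0,3,1,4)$ we may assume
$p\nmid w^0_{03}$. Then (1) and (2) hold for
$$w=w^0+p\sum_h\zeta_h\gamma_h,\qquad \zeta_h\in\Z.$$

Let $i\geq1$, and let $ij$ and $il$ be distinct edges of $G$. There is a
$4$-cycle of $G$ containing $ij$ but not $il$. If $j\geq1$, there is one in the
complete graph on $1,\ldots,d-1$. If $j=0$, take $(i,0,i',l')$ with $i'\geq3$,
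$i'\neq i$ and $l'\in\{1,2\}\setminus\{l\}$. So, for fixed $i\geq 1$, the
$w_{ij}$ are pairwise nonproportional affine functions of $\zeta$, and at most
one of them is constant. Hence their reciprocals are linearly independent over
$\Q$. It follows that the conditions
\begin{equation}\label{e1}
\sum_{j\neq i}c_j/w_{ij}\neq0\qquad
(i\geq1,\ \ 0\neq (c_j)\in\Z^{d-1},\ \ |c_j|\leq\kappa)
\end{equation}
hold outside the zero set of a nonzero polynomial in $\zeta$, whose degree is
bounded independently of $q$. So they hold for some integer vector $\zeta$ of
bounded size. For large $q$ all the resulting $w_{ij}$ are positive, and then
$w_{ij}\leq q-1$ by (1).

By (\ref{e1}), for each $(c_{ij})$ as in (4), the linear form
$\sum c_{ij}(\sigma_i+\sigma_j)/w_{ij}$ in $\sigma_1,\ldots,\sigma_{d-1}$ is
nonzero. Choose rational numbers $1<\sigma_j<q/(q-1)$ at which none of these
forms vanishes, and put $a_{ij}=(\sigma_i+\sigma_j)/w_{ij}$. Then (3) and (4)
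hold. Finally multiply all $\sigma_j$ and $a_{ij}$ by a common denominator.
\end{proof}

\begin{lemma}\label{l3}
Let $0\neq P\in A$. If $q$ is sufficiently large in terms of $P$, and the
$w_{ij}$ are as in Lemma~\ref{l2}, then there are a $k$-point $(m,b)$ of
$\Spec A$ with $P(m,b)\neq0$ and a polynomial $\phi\in k[y]$ of degree at most
$q$ such that
$$\ord_{y=b_j}(\phi-m_j^q)=w_{0j}\quad\mbox{for all}\quad j\geq1.$$
\end{lemma}
\begin{proof}
We may assume that $P$ is a polynomial which vanishes outside $\Spec A$, and
that $q>\deg P$. Choose $(m_j,b_j)$ for $j\geq3$ so that $P$ remains a nonzero
polynomial in $m_1,b_1,m_2,b_2$. The polynomial
$G=\prod_{j\geq3}(y-b_j)^{w_{0j}}$ has degree $q+\epsilon-2\leq q$, and its
derivative is nonzero because $p\nmid w_{03}$.

Let $\phi_0$ be the polynomial of degree less than $\deg G$ which is congruent
to $m_j^q$ modulo $(y-b_j)^{w_{0j}}$ for all $j\geq3$. For a general
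$\lambda\in k$, the polynomial $\phi=\phi_0+\lambda G$ has the required orders
for $j\geq3$, and $\phi'\neq0$.

As $\phi$ is not a $p$-th power, $m^q-\phi(b)$ is irreducible. So no nonzero
polynomial of degree less than $q$ vanishes on the plane curve $m^q=\phi(b)$.
Take for $(m_1,b_1)$ and $(m_2,b_2)$ two general points of this curve. Then
$P(m,b)\neq0$ and $\phi'(b_1)\phi'(b_2)\neq0$.
\end{proof}

\noindent\underline{Proof of Theorem}~\ref{t1}:\quad The required property of
$C$ is invariant under ${\rm PGL}_3$. So we may assume that $U$ is invariant and
consists of nonsingular curves. By Lemma~\ref{l1}~(1) there is a nonzero
$\Phi\in A[t]$ such that the curve $f=0$ lies in $U$ wherever $\Phi\neq0$.

\vspace{5pt}
\noindent{\bf Step 1. The degeneration}.\quad Write
$\Phi=\sum_\alpha\Phi_\alpha T^\alpha$ in $A[[T]]$. Among the exponents with
$\Phi_\alpha\neq0$, only finitely many are minimal for the componentwise order.
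Let $\kappa\geq 1$ bound their entries, and let $P$ be the product of their
coefficients. For large $q=p^e$, choose $w,a,\sigma$ by Lemma~\ref{l2}, and
then $(m^0,b^0)$ and $\phi^0$ by Lemma~\ref{l3}.

Let $B$ be the completion of $A[u_{ij}^{\pm1},\tau]$ at the point
$(m^0,b^0,u^0,0)$. The values $u^0_{ij}\in k^*$ will be fixed in Step~3. Define
$$A[[T]]\longrightarrow B,\qquad T_{ij}\mapsto u_{ij}\tau^{a_{ij}},$$
and let $\sC\subset\PP^2_B$ be the flat family $f=0$. Its locus $\tau=0$ is the
union of the families of lines $C_i=\{\tau=\ell_i=0\}$.

By Lemma~\ref{l2}~(4), the least value of $\sum a_{ij}\alpha_{ij}$ on the
exponents of $\Phi$ is attained exactly once, at a minimal exponent. Since $P$
is a unit in $B$, the image of $\Phi$ in $B$ is a unit times a power of $\tau$.
Hence every fiber of $\sC$ with $\tau\neq0$ lies in $U$.

By Lemma~\ref{l1}~(2) with $N>a_{ij}$, on the open set $z\Pi_{ij}\neq0$ of
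$\sC$ we have
\begin{equation}\label{e2}
X_iX_j=\tilde u_{ij}\tau^{a_{ij}},\quad\mbox{where}\quad
X_i\equiv\ell_i,\ \ X_j\equiv\ell_j,\ \ \tilde u_{ij}\equiv u_{ij}\pmod\tau.
\end{equation}
The functions $X_i,X_j$ depend on the pair $ij$. The open sets
$$U_i=\{\ell_l\neq0\mbox{ for all }l\neq i\},\qquad
U_{ij}=\{z\Pi_{ij}\neq0,\ \tilde u_{ij}\neq0\}$$
cover the closed fiber, and therefore they cover $\sC$.

\vspace{5pt}
\noindent{\bf Step 2. A new model of the ruled surface}.\quad The bundle of
lines in $F^{e*}V|_\sC$ is
$$Y=\{\alpha x^q+\beta y^q+\gamma z^q=0\}\subset
\sC\times\PP^2_{(\alpha:\beta:\gamma)}.$$
The function $\psi=-\alpha/\beta$ is a fiber coordinate where $z\neq0$, and
$\psi'=-\gamma/\beta$ is one where $x\neq0$. For $j\geq1$ put $v_j=m_j^q$ and
$$\xi_j=\tau^{-\sigma_j}(\psi-v_j),\qquad
\xi_j'=\tau^{-\sigma_j}(\psi'-b_j^q).$$
Since $y^q=\psi x^q+\psi'z^q$ and $q$ is a power of $p$, on $U_j$ we have
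\begin{equation}\label{e3}
\xi_j+(z/x)^q\,\xi_j'=\tau^{-\sigma_j}(\ell_j/x)^q\ \in\ \tau\sO_{U_j}.
\end{equation}
The last inclusion holds because $f=0$ gives $\ell_j/x\in(t)\sO_{U_j}$, and
$q\min a_{il}>\sigma_j$.

We define a $\PP^1$-bundle $Y'\to\sC$, equal to $Y$ where $\tau\neq0$, as
follows. Over $U_0$ it is $Y$. Over $U_j$, for $j\geq 1$, it has the fiber
coordinate $\xi_j'$. By (\ref{e3}), $\xi_j$ is also a fiber coordinate on
$U_j\cap\{z\neq0\}$. Over $U_{ij}$ it has the fiber coordinate $\xi_{ij}$ below,
where we write $w=w_{ij}$ and $\tilde u=\tilde u_{ij}$:
\begin{align}
\xi_{0j}&=\frac{\psi-v_j}{X_j^{w}}=\frac{X_0^{w}\,\xi_j}{\tilde u^{w}}
&&(j\geq1),\label{e4}\\
\xi_{ij}&=\frac{X_j^{w}\,\xi_i}{v_i-v_j+\tau^{\sigma_i}\xi_i}
=\frac{\tilde u^{w}\,(v_j-v_i+\tau^{\sigma_j}\xi_j)}{X_i^{w}\,\xi_j}
&&(1\leq i<j).\label{e5}
\end{align}
In each line the two expressions agree by (\ref{e2}), because
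$a_{ij}w_{ij}=\sigma_i+\sigma_j$.

We check that these charts glue. Where $\tau\neq0$, the functions $X_i,X_j$ are
units by (\ref{e2}), so each chosen coordinate is a fiber coordinate of $Y$. A
point with $\tau=0$ which lies in two of the open sets lies on exactly one
component. If this point is in $U_{ij}$ and on $C_i$, then $X_j$ is a unit
there, and the first expression in (\ref{e4}) or (\ref{e5}) is an invertible
fractional linear change of the coordinate of $U_i$. If it is on $C_j$, we use
the second expression in the same way. The cocycle condition holds because
$\tau$ is a nonzerodivisor on $\sC$. So $Y'$ exists. It is projective over
$\sC$, since $T_{Y'/\sC}$ is relatively ample.

\vspace{5pt}
\noindent{\bf Step 3. Sections over $\tau=0$}.\quad Modulo $\tau$, the formulas
(\ref{e3}), (\ref{e4}) and (\ref{e5}) are defined over $A[u_{ij}^{\pm1}]$. They
give the following description of $Y'$.

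For $j\geq1$ we have $\sum_{l\neq j}w_{jl}=q$, and
$$\eta_j=\xi_j\,z^{-q}\prod_{l\neq j}\ell_l^{w_{jl}}
=-\xi_j'\,x^{-q}\prod_{l\neq j}\ell_l^{w_{jl}}$$
is a fiber coordinate on the whole of $C_j$. So $Y'|_{C_j}=C_j\times\PP^1$.

On $C_0$, the complement of the section $\psi=\infty$ in $Y$ is the total space
of $\sO(q)$, whose sections are the polynomials $\psi=\phi(y)$ of degree at most
$q$. By (\ref{e4}), the complement of this section in $Y'$ is a torsor under a
line bundle of degree $q-\sum w_{0j}=-\epsilon$. Its sections are the
polynomials $\phi$ such that
\begin{equation}\label{e6}
\deg\phi\leq q,\qquad\phi\equiv m_j^q\pmod{(y-b_j)^{w_{0j}}}\quad(j\geq1).
\end{equation}
For such a $\phi$, let $\phi_j$ be the value of
$(\phi-m_j^q)/(y-b_j)^{w_{0j}}$ at $y=b_j$.

A polynomial $\phi$ satisfying (\ref{e6}) and nonzero constants $\eta_j$ glue to
a section over the union of the lines if and only if
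\begin{equation}\label{e7}
\eta_j=c_{0j}\,\phi_j\,u_{0j}^{w_{0j}}\quad(j\geq1),\qquad
\eta_i\eta_j=c_{ij}\,u_{ij}^{w_{ij}}\quad(1\leq i<j).
\end{equation}
Here the $c_{ij}$ are units of $A$, read off from (\ref{e4}) and (\ref{e5}).

By Lemma~\ref{l3} all the $\phi^0_j$ are nonzero. So we can choose
$u^0_{ij}\in k^*$ such that (\ref{e7}) holds at $(m^0,b^0)$ for $\phi=\phi^0$
and $\eta_1=\cdots=\eta_{d-1}=1$. This fixes $B$. It also gives a section $s$ of
$Y'$ over the closed fiber, for which $N=s^*T_{Y'/\sC}$ has total degree
$-\epsilon$. Let $\Sigma$ be the scheme of sections of $Y'$, as in
Remark~\ref{r1}~(5).

\vspace{5pt}
\noindent{\bf Claim}.\quad The element $\tau$ is not nilpotent in
$\sO_{\Sigma,s}$.
\vspace{5pt}

\noindent\underline{Proof of the claim}:\quad We have
$\dim B=2d-1+\binom d2$ and $\chi(N)=1-\epsilon-\binom{d-1}2$. Therefore
$$\dim\sO_{\Sigma,s}\geq 3d-1-\epsilon.$$

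The ring $\sO_{\Sigma,s}/(\tau)$ has the same completion as the local ring at
$s$ of the scheme of sections over $\Spec A[u_{ij}^{\pm1}]$, which is locally of
finite type over $k$. It is an open condition that a section avoids
$\psi=\infty$ on $C_0$ and $\eta_j=0,\infty$ on each $C_j$. So the $k$-points
near $s$ are tuples $(m,b,u,\phi,\eta)$ satisfying (\ref{e6}) and (\ref{e7}).

We count them. The $b_j$ give $d-1$ parameters, and $m_3,\ldots,m_{d-1}$ give
$d-3$. The conditions (\ref{e6}) for $j\geq3$ leave an affine space of
polynomials $\phi$ of dimension $(q+1)-(q+\epsilon-2)=3-\epsilon$. Now $m_1$ and
$m_2$ are determined. The $\eta_j$ give $d-1$ more parameters, and (\ref{e7})
leaves finitely many choices for $u$. Hence
$$\dim\sO_{\Sigma,s}/(\tau)\leq 3d-2-\epsilon<\dim\sO_{\Sigma,s},$$
and the claim follows.

\vspace{5pt}

Choose a point of $\Spec\sO_{\Sigma,s}$ with $\tau\neq0$. Over its residue field
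we get a curve $C$, which lies in $U$ by Step~1, and a section of $Y'|_C=Y|_C$.
The normal bundle of this section has degree $-\epsilon$, since degrees are
constant in flat families. The section is a line subbundle
$L\subset F^{e*}V|_C$, with quotient $L'$ say, and its normal bundle is
$L^{-1}\otimes L'$. Thus $\deg L-\deg L'=\epsilon$. The curves in $U$ with such a
subbundle form a constructible set, namely the image of an open subset of a Quot
scheme. This set is nonempty, so it has a $k$-point $C$.

Finally, suppose that $F^{(e-1)*}V|_C$ has two HN slopes, with difference $l>0$.
Its HN filtration pulls back to that of $F^{e*}V|_C$, so $pl=\epsilon$. This
forces $p=2$ and $l=1$. But $l\equiv dp^{e-1}\pmod 2$, which is a contradiction
for $e\geq2$. \hfill$\Box$

\begin{rmk}
In [T2] it is observed that, in a bounded family of bundles on a curve, the
number of Frobenius pull backs needed to reach the strong HN filtration can be
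unbounded. By Theorem~\ref{t1}, for the restrictions of the single bundle $V$
this number is unbounded on every nonempty open subset of $|\sO(d)|$. The proof
does not cover $d=4$.
\end{rmk}

\section{Restriction to very general hypersurfaces}

\begin{notations}\label{n2}
Fix $n\geq2$ and $d\geq 2$. Let $Z\subset\PP^n\times|\sO(d)|$ be the universal
hypersurface. The projection ${\rm pr}:Z\to\PP^n$ is the bundle of lines in the
bundle $M$ of Lemma~\ref{kernel}. Let $K$ be the function field of $|\sO(d)|$,
let $D=\{f=0\}\subset\PP^n_K$ be the generic hypersurface, and let
$\sK=k(Z)=K(D)$.

Up to the end of Proposition~\ref{p2}, degrees on $D$ are divided by $d$, so
that $\sO_D(1)$ has degree $1$. As $\Pic D$ is a quotient of $\Pic Z$, it is
generated by $\sO_D(1)$. So {\em every divisor on $D$ has integer degree}. The
divisors $\Gamma_i=D\cap\{x_i=0\}$, $0\leq i\leq n$, are prime and have degree
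$1$. We fix local equations $t_i=x_i/x_{i'}$ for them, where $i'\neq i$.
\end{notations}

The next definition is Klyachko's description [Kl] of equivariant sheaves, with
real weights allowed as for parabolic bundles. The interplay between
differentiation and division of the weights by $p$ also appears in Monsky's work
on syzygy gaps [Mo2].

\begin{defn}
A {\em weighted space} $\bV$ of rank $r$ consists of $n+1$ bases
$(e_{i1},\ldots,e_{ir})$ of $k^r$, $0\leq i\leq n$, together with real numbers
$\nu_{ij}$. We put $\|\bV\|=\max|\nu_{ij}|$.

Let $S\subseteq\sK^r$ be a subspace of dimension $s>0$, and let $\omega$
generate $\wedge^sS$. For a prime divisor $\Gamma$ of $D$, let
$\ord_\Gamma\omega$ be the least order of a coordinate of $\omega$. This is the
same for all bases of $k^r$. For $J\subseteq\{1,\ldots,r\}$ with $|J|=s$, let
$\omega_{iJ}$ be the $J$-th coordinate of $\omega$ in the $i$-th basis, and let
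$\nu_{iJ}=\sum_{j\in J}\nu_{ij}$. We define
$h(S)=-\sum_\Gamma\ord_\Gamma(\omega)\deg\Gamma$ and
\begin{equation}\label{e8}
\deg S=-h(S)+\sum_{i=0}^n\min_J
\big(\ord_{\Gamma_i}\omega_{iJ}-\ord_{\Gamma_i}\omega+\nu_{iJ}\big).
\end{equation}
These numbers do not depend on the choice of $\omega$. We put
$\mu(S)=\deg S/s$ and $\deg 0=0$.

Let $\mu_0(\bV)$ be the largest slope of a nonzero subspace defined over $k$.
We call $\bV$ {\em bad} if $\mu(S)>\mu_0(\bV)$ for some $S\subseteq\sK^r$.
\end{defn}

If we scale $\omega$ so that one coordinate is $1$, we see that $h(S)$ is a
nonnegative integer, and that it vanishes only if $S$ is defined over $K$. By
(\ref{e8}),
\begin{equation}\label{e9}
|\mu(S)+h(S)/s|\leq(n+1)\|\bV\|.
\end{equation}

For $q\in p^{\Z}$, let $\bV^{(q)}$ be obtained by raising the coordinates of the
$e_{ij}$ to the $q$-th power and multiplying the weights by $q$. For $q<1$ these
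are the Frobenius roots of $\bV$. For $q\geq1$, let $S^{(q)}$ be the span of the
coordinatewise $q$-th powers of the vectors in $S$. Its degree in $\bV^{(q)}$ is
$q\deg S$. Also $\mu_0(\bV^{(q)})=q\mu_0(\bV)$.

Suppose the weights of $\bV$ lie in $\frac1c\Z$ with $p\nmid c$. Since $D$ is
transversal to the coordinate strata, the hypersurface
$D_c=\{f(x_0^c,\ldots,x_n^c)=0\}$ is smooth. It is a Galois cover of $D$, and its
function field $\sK_c$ contains the $t_i^{1/c}$. Let $\sE(\bV)\subset\sK_c^r$ be
the reflexive sheaf on $D_c$ which is $\sO^r$ away from the coordinate
hyperplanes, and which has the basis $(t_i^{-\nu_{ij}}e_{ij})_j$ at the generic
points over $\Gamma_i$. We normalize degrees on $D_c$ so that pull back from $D$
preserves them.

Then subspaces $S\subseteq\sK^r$ correspond to Galois invariant saturated
subsheaves of $\sE(\bV)$. Computing the divisor of the rational section $\omega$
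of the determinant shows that (\ref{e8}) is the degree of the subsheaf. In
particular the HN filtration of $\sE(\bV)$ is given by subspaces of $\sK^r$.
Moreover $F^*\sE(\bV)=\sE(\bV^{(p)})$.

\begin{lemma}\label{l4}
Given $n$ and $\rho$, there is an integer $Q=Q(n,\rho)\geq 1$ with the following
property. If $\bV$ is bad and of rank at most $\rho$, then there is a bad $\bV'$
of the same rank, with weights in $\frac1Q\Z$ and $\|\bV'\|\leq\|\bV\|+1$.
\end{lemma}
\begin{proof}
Keep the bases and the subspace $S$ fixed. By (\ref{e8}), the validity of
$\mu(S)>\mu_0(\bV)$ depends only on the signs ($+$, $0$ or $-$) at $\nu$ of the
forms
$$c_0+\sum c_{ij}\nu_{ij},\qquad c_0,c_{ij}\in\Z,\quad|c_{ij}|\leq\rho.$$
This set of forms is stable under integer translations of $\nu$, and only
finitely many of them have a zero in the closed unit cube. So their signs divide
the cube into finitely many cells. Each cell is defined by rational linear
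equations and inequalities, and so contains a rational point. Choose one such
point in each cell, for each rank up to $\rho$, and let $Q$ be a common
denominator. Now replace $\nu$ by the chosen point of its cell, after
translating the cube by an integer vector so that it contains $\nu$.
\end{proof}

The next lemma adapts to fractional weights the second fundamental form argument
of [Fl] and [L2].

\begin{lemma}\label{l5}
Let $q=p^e\geq1$, and suppose that $\bV^{(q)}$ has weights in $\frac1c\Z$ with
$p\nmid c$. Let $0=S_0\subset\cdots\subset S_l=\sK^r$ be subspaces such that the
$S_a^{(q)}$ give the HN filtration of $\sE=\sE(\bV^{(q)})$, and suppose this
filtration is strong. Put
$$\mu_a=\frac{\deg S_a-\deg S_{a-1}}{\dim S_a-\dim S_{a-1}},$$
with degrees taken in $\bV$. If $S_a$ is not defined over $\sK^p$, then
$\mu_a-\mu_{a+1}\leq2/d$.
\end{lemma}
\begin{proof}
Let $\sT$ be the restriction to $D$ of the sheaf of vector fields on $Z$ which
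are logarithmic along $x_0\cdots x_n=0$. The logarithmic tangent bundle of
$\PP^n$ is trivial, so there is an exact sequence
$$0\longrightarrow T_{Z/\PP^n}|_D\longrightarrow\sT\longrightarrow\sO_D^n
\longrightarrow0.$$
Here $T_{Z/\PP^n}|_D$ is a quotient of $M|_D$. Apply Lemma~\ref{kernel} to a
general plane section of $D$ over $\overline K$. With our normalization it gives
$\mu_{min}(\sT)\geq-2/d$.

Write $S=S_a$. Derivations act on $\sK^r$ coordinatewise, and this gives a
$\sK$-linear map
$$\theta:\sT\otimes\sK={\rm Der}_k(\sK)\longrightarrow\Hom_\sK(S,\sK^r/S).$$
It is nonzero because $S$ is not defined over $\sK^p$. The sheaf
$\sI=\theta(\sT)$ is a torsion free quotient of $\sT$, so $\mu(\sI)\geq-2/d$.
Let $\varphi:D_c\to D$ be the covering map composed with $F^e$, and let
$\sS\subset\sE$ correspond to $S^{(q)}$. At the generic point, $\varphi^*\sI$ is
a subspace of $\shom(\sS,\sE/\sS)$.

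\vspace{5pt}
\noindent{\bf Claim}.\quad This inclusion is regular in codimension one.
\vspace{5pt}

\noindent\underline{Proof of the claim}:\quad Let $\Gamma$ be a prime divisor of
$D$. If $\Gamma=\Gamma_i$, write $e_j,\nu_j,t$ for $e_{ij},\nu_{ij},t_i$.
Otherwise let $(e_j)$ be the standard basis, and put $\nu_j=0$ and $t=1$. Choose
$J$ which minimizes $\ord_\Gamma\omega_J+\nu_J$. Then $S$ has a basis
$$s_j=e_j+\sum_{m\notin J}g_{mj}e_m\quad(j\in J),\qquad
\ord_\Gamma g_{mj}\geq\nu_j-\nu_m,$$
since $g_{mj}=\pm\omega_{(J\setminus j)\cup m}/\omega_J$. The map
$\theta(\partial)$ has the matrix $(\partial g_{mj})$. If $\partial$ lies in the
stalk of $\sT$ at $\Gamma$, then it preserves $\sO_{D,\Gamma}$, and
$\partial t\in t\sO_{D,\Gamma}$. Hence
$\ord_\Gamma\partial g_{mj}\geq\nu_j-\nu_m$.

At a prime divisor of $D_c$ over $\Gamma$, the sheaf $\sS$ has the basis
$t^{-q\nu_j}s_j^{(q)}$, $j\in J$, and $\sE/\sS$ has the basis
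$t^{-q\nu_m}e_m^{(q)}$, $m\notin J$. In these bases
$\varphi^*\theta(\partial)$ has the entries
$t^{q(\nu_m-\nu_j)}(\partial g_{mj})^q$. They are regular, as claimed.

\vspace{5pt}

By the claim and Remark~\ref{r1}~(3),
$$-2q/d\leq\mu(\varphi^*\sI)\leq\mu_{max}\big(\shom(\sS,\sE/\sS)\big)
\leq q(\mu_{a+1}-\mu_a).$$
This gives the lemma.
\end{proof}

\begin{prop}\label{p1}
Let $d>d_1(n,\rho):=8(n+1)\rho^3Q(n,\rho)$. Then no weighted space of rank at
most $\rho$ is bad.
\end{prop}
\begin{proof}
Suppose otherwise. By Lemma~\ref{l4} there is a bad $\bV$ of rank at most $\rho$
with weights in $\frac1Q\Z$. Choose one with $\|\bV\|$ minimal.

Let $c$ be the prime to $p$ part of $Q$. For a large power $q_1$ of $p$, the
weights of $\bV^{(q_1)}$ lie in $\frac1c\Z$, and the HN filtration of
$\sE(\bV^{(q_1)})$ is strong. Its first member has slope greater than
$\mu_0(\bV^{(q_1)})$, so it is not defined over $k=\bigcap_e\sK^{p^e}$. Hence
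there is a largest power $q_2\geq1$ of $p$ such that the whole filtration is
defined over $\sK^{q_2}$. Write its members as $S_a^{(q_2)}$, and put
$$q=q_2/q_1,\qquad \bV'=\bV^{(1/q)}.$$
From now on degrees are taken in $\bV'$. We have $\mu(S_1)>\mu_0(\bV')$, so
$\bV'$ is bad. Also some $S_a$ is not defined over $\sK^p$.

Put $\bar q=\max(1,q)$. By (\ref{e8}), all degrees in $\bV'$ lie in
$\frac1{Q\bar q}\Z$. So Lemma~\ref{l5}, applied to $\bV'$ and $q_2$, gives
$$\frac1{\rho^2Q\bar q}\leq\mu_a-\mu_{a+1}\leq\frac2d.$$
As $d>d_1$, we get $q=\bar q>4(n+1)\rho$.

By Lemma~\ref{l4} for $\bV'$ and the minimality of $\bV$, we have
$\|\bV\|\leq\|\bV\|/q+1$. Therefore $\|\bV\|\leq2$, and
$$(n+1)\|\bV'\|\leq 2(n+1)/q<1/(2\rho).$$
If $h(S_1)\geq1$, then (\ref{e9}) gives $\mu(S_1)<-1/(2\rho)<\mu_0(\bV')$, which
is false. So $h(S_1)=0$, and $S_1$ is defined over $K$.

By (\ref{e8}), the degree of a subspace defined over $K$ depends only on which
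coordinates $\omega_{iJ}$ vanish. The subspaces with the same vanishing
coordinates as $S_1$ form a nonempty locally closed subscheme of a Grassmannian
over $k$. This subscheme has a $k$-point. Hence $\mu(S_1)\leq\mu_0(\bV')$, a
contradiction.
\end{proof}

\begin{prop}\label{p2}
Let $W$ be a torsion free sheaf on $\PP^n$ of rank at most $\rho$, with
$\mu_{max}(W)<0$. If $d>d_1(n,\rho)$, then $H^0(D,W|_D)=0$.
\end{prop}
\begin{proof}
Let $\sO_Z(0,m)$ be the pull back of $\sO(m)$ from $|\sO(d)|$. If
$H^0(D,W|_D)\neq0$, then ${\rm pr}^*W\otimes\sO_Z(0,m)$ has a nonzero section for
some $m\geq 0$. This gives a nonzero map
$$W^\vee\longrightarrow\sQ:={\rm pr}_*\sO_Z(0,m)={\rm Sym}^m(M^\vee).$$
Its image has rank at most $\rho$. It has positive degree, because
$\mu_{min}(W^\vee)>0$.

The bundle $\sQ$ is equivariant for the dense torus ${\mathbb G}_m^n$ of $\PP^n$.
By Borel's fixed point theorem on the Quot scheme, $\sQ$ has an invariant
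subsheaf with the same Hilbert polynomial as this image. Let $G$ be the first
member of the HN filtration of that subsheaf. It is invariant, semistable and of
positive slope. So $W_0=G^\vee$ is equivariant, reflexive and semistable, of
negative slope and of rank $r\leq\rho$. The nonzero map
${\rm pr}^*G\to\sO_Z(0,m)$ gives a nonzero section of $W_0|_D$.

Over the torus, $W_0$ is freely generated by its space $k^r$ of invariant
sections. On the union of the torus and the open orbit in $\{x_i=0\}$, it is free
with a basis of eigenvectors ([Kl]). Up to units this basis has the form
$t_i^{-\nu_{ij}}e_{ij}$, with $e_{ij}\in k^r$ and $\nu_{ij}\in\Z$. So we get a
weighted space $\bV$ with $\sE(\bV)=W_0|_D$, where $c=1$.

A subspace defined over $k$ gives a subsheaf of $W_0$ on $\PP^n$, whose degree is
again (\ref{e8}). Hence $\mu_0(\bV)<0$. But the section of $W_0|_D$ spans a line
of degree at least $0$. So $\bV$ is bad, contrary to Proposition~\ref{p1}.
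\end{proof}

\noindent\underline{Proof of Theorem}~\ref{t2}:\quad Put $\rho=2^r\delta$ and
$d_0=d_1(n,\rho)+1$, and let $d\geq d_0$. Let $Z_X\subset X\times|dH|$ be the
universal divisor and let $D_X$ be its generic fiber over $|dH|$. Since $Z_X$ is
a projective bundle over $X$, the map $D_X\to X$ is flat, and
$\Pic X\to\Pic D_X$ is surjective. By Remark~\ref{r1}~(1) it is enough to show
that $F^{e*}E|_{D_X}$ is semistable for every $e$.

Suppose it has a subsheaf $S$ of rank $s$ and of larger slope. Write
$\det S=L|_{D_X}$ with $L\in\Pic X$. Then $\deg L>s\mu(F^{e*}E)$. By
Remark~\ref{r1}~(3), the sheaf
$$W=(\wedge^sF^{e*}E)^{\vee\vee}\otimes L^{-1}$$
is semistable. It has negative slope and rank at most $2^r$, and the inclusion of
$S$ gives a nonzero section of $W|_{D_X}$. As $W$ is torsion free, $W|_{Z_X}$ is
flat over $|dH|$. By semicontinuity, the restriction of $W$ to {\em every} member
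of $|dH|$, over any extension of $k$, has a nonzero section.

A general linear projection $\pi:X\to\PP^n$ is finite, flat and separable, of
degree $\delta$. So $\pi_*W$ is torsion free of rank at most $\rho$. Let $G$ be
the first member of its HN filtration. By Remark~\ref{r1}~(1) the sheaf $\pi^*G$
is semistable, and it has a nonzero map to $W$. Hence
$\mu_{max}(\pi_*W)=\mu(G)<0$. On the other hand, for the generic hypersurface $D$
of Notations~\ref{n2}, the divisor $\pi^{-1}D$ is a member of $|dH|$. Therefore
$$H^0(D,(\pi_*W)|_D)=H^0(\pi^{-1}D,W|_{\pi^{-1}D})\neq0.$$
This contradicts Proposition~\ref{p2} and proves the first assertion.

By openness of semistability, for each $e$ there is now a dense open subset of
$|dH|$ on whose members $F^{e*}E$ is semistable. The intersection of these
countably many open sets gives the second assertion. \hfill$\Box$

\begin{rmk}
The bound $d_0$ must depend on the rank. For a given $d$, choose $e$ such that
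the HN filtration of $F^{e*}M$ on $\PP^n$ is strong. This bundle is a subbundle of
a trivial bundle and has no nonzero section, so all its HN slopes are negative.
But the equation of a hypersurface $D$ of degree $d$ gives a nonzero section of
$F^{e*}M|_D$. So one of the graded pieces is not semistable on the generic $D$.
\end{rmk}

\begin{rmk}
By Theorem~\ref{t1}, ``very general'' cannot be replaced by ``general'' in
Theorem~\ref{t2}, even if $d_0$ is allowed to depend on $E$. Over
$k=\overline{\mathbb F}_p$, neither theorem decides whether some member of $|dH|$
defined over $k$ preserves strong semistability.
\end{rmk}

\end{document}
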